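\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs,geometry,hyperref}

\newcommand{\Aa}{\mathscr{A}}
\newcommand{\Bb}{\mathscr{B}}
\newcommand{\Pp}{\mathscr{P}}
\newcommand{\Mm}{\mathfrak{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dom}{Dom}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Ex}[Def]{Example}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Th}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}

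\title{Generalized Crossed Products and the\\ Reconstruction of Noncommutative Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a reconstruction theorem for real spectral triples of dimension two, assuming neither commutativity nor any symmetry. Suppose that the triple satisfies the finiteness, spin, closedness and connectedness conditions and that $K_0$ has finite rank. Then it is either the Dirac operator of a closed Riemannian $2$-orbifold with coefficients in a bundle of matrix algebras, or a flat triple on an algebra Morita equivalent to $A_\theta\rtimes\Z/k$, with $\theta$ irrational and $k\in\{1,2,3,4,6\}$. The proof treats the generalized crossed product by the half-spinor bimodule as a frame bundle.
\end{abstract}

\tableofcontents

\section{Introduction}

Two results lie behind this article. The first is Connes' reconstruction theorem \cite{Con13}: a commutative spectral triple subject to a short list of axioms comes from a closed manifold. The second, due to Gabriel and Grensing \cite{GG}, extends a two-sided connexion on a Hilbert bimodule to derivations of the generalized crossed product, and thereby lifts spectral triples to noncommutative circle bundles. Connes' axioms were formulated for noncommutative algebras \cite{Con96}, and one would like to know which spaces they describe there. We answer this question for closed spin geometries of dimension two, by applying the extension procedure to a bimodule which the triple itself provides.

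Consider first a closed Riemannian spin surface. Its half-spinors form a line bundle, and the generalized crossed product by its module of sections is the algebra of functions on the bundle of spin frames. The Dirac operator is the restriction of a complex vector field $\db$ on this $3$-manifold. If $N$ denotes the number operator of the circle action, then
\begin{equation}\label{Eq:Intro}
[\partial,\db]=\kappa N,
\end{equation}
where $\kappa$ is the Gaussian curvature.

This picture survives when the algebra is noncommutative. The real structure forces the Dirac operator to be a two-sided connexion on the half-spinors. Closedness yields a version of \eqref{Eq:Intro} in which $\kappa$ is \emph{central}. A surface with trivial centre therefore has constant curvature, and a Lie group acts on its frame bundle although no symmetry was assumed. The work lies in showing that a large centre, or a non-zero curvature, forces the surface to have ordinary points.

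Our main result is the following (see Theorem \ref{Thm:Main} and Corollary \ref{Cor:Main}; the axioms are listed in Definition \ref{Def:Surface}).

\begin{Th}
Every noncommutative surface $(\Aa,H,D,J,\gamma)$ is of exactly one of the following two kinds.
\begin{enumerate}
\item[(i)] It is the Dirac operator of a closed oriented Riemannian $2$-orbifold, with coefficients in a bundle of matrix algebras.
\item[(ii)] It is the flat triple on a corner of an irrationally twisted algebra of a crystallographic group. The $C^*$-closure of $\Aa$ is then Morita equivalent to $A_\theta\rtimes\Z/k$, with $\theta\notin\Q$ and $k\in\{1,2,3,4,6\}$.
\end{enumerate}
In particular, a noncommutative surface with the $K$-theory of the sphere, or of a surface of genus at least two, is of the first kind.
\end{Th}

The standard example of the second kind is the noncommutative torus. The theorem says that, up to Morita equivalence and four finite quotients, it is the only one.

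The reconstruction theorems for noncommutative algebras which we know start from additional structure: a commutative base or a torus action in the work of \'Ca\'ci\'c \cite{Cac12,Cac15}, or a prescribed algebra and symmetry in \cite{PS}. The closest result is due to Hawkins \cite{Haw}, who showed that among surfaces only the torus admits a deformation compatible with its geometry. That obstruction is perturbative and says nothing about algebras which are not given as deformations. There are algebraic analogues in the classification of noncommutative curves \cite{AS,RV}. For constant positive curvature we use Wassermann's theorem \cite{Was}. For constant negative curvature and commutative algebras, a related converse theorem is due to Adve \cite{Adv}. Triples which are not closed, and higher dimensions, are not treated here.

\medbreak
\noindent The plan is as follows.
\begin{itemize}
\item Section \ref{Sec:Axioms} gives the axioms and the two families of models.
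\item Section \ref{Sec:GCP} constructs the frame bundle and its structure equations.
\item Section \ref{Sec:Centre} shows that the spectrum of its centre is a manifold, and reduces the problem to constant curvature.
\item Section \ref{Sec:Flat} extracts a crystallographic group from a flat surface.
\item Section \ref{Sec:Neg} excludes constant negative curvature when the centre is small. A holomorphic section must have zeros, whereas in the absence of points no $K$-theory class can be lost in a limit of bounded energy.
\item Section \ref{Sec:Main} assembles the proof, and Section \ref{Sec:Ex} discusses examples.
\item The appendix contains the elliptic theory on the frame bundle.
\end{itemize}

\section{Spectral triples of dimension two}\label{Sec:Axioms}

\subsection{The axioms}

Scalar products are linear in the second variable. The letters $c,C$ denote positive constants.

\begin{Def}\label{Def:Surface}
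Let $(\Aa,H,D,\gamma)$ be an even spectral triple, where the unital $*$-algebra $\Aa\subseteq\mathbb B(H)$ is stable under holomorphic functional calculus in its closure $A$. Together with an antiunitary $J$, it is a \emph{noncommutative surface} if the following conditions hold.
\begin{enumerate}
\item[(S1)] \emph{Reality and order one.} We have $J^2=-1$, $JD=DJ$ and $J\gamma=-\gamma J$. For $a,b\in\Aa$, the operator $Jb^*J^{-1}$ commutes with $a$ and with $[D,a]$. We write $\xi b:=Jb^*J^{-1}\xi$.
\item[(S2)] \emph{Dimension.} We have $(1+D^2)^{-1}\in\mathcal L^{1,\infty}$, and $\omega(T):=\Tr_\omega(T(1+D^2)^{-1})$ satisfies $\omega(1)>0$ for a fixed Dixmier trace. We put $\tau:=\omega/\omega(1)$, which is a trace on $A$ by \cite{CGS}.
\item[(S3)] \emph{Finiteness.} The space $H_\infty:=\bigcap_k\dom D^k$ is a right $\Aa$-module with an $\Aa$-valued scalar product which admits a finite frame, and $(\xi|\eta)=\tau(\langle\xi,\eta\rangle_\Aa)$.
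\item[(S4)] \emph{Spin.} The half-spinors form a Hilbert bimodule: with ${}_\Aa\langle\xi,\eta\rangle:=\langle J\xi,J\eta\rangle_\Aa$, we have ${}_\Aa\langle\xi,\eta\rangle\zeta=\xi\langle\eta,\zeta\rangle_\Aa$ on $H^-_\infty$.
\item[(S5)] \emph{Closedness.} We have $\omega(\gamma[D,a][D,b])=0$ for $a,b\in\Aa$.
\item[(S6)] \emph{Connectedness.} If $a\in\Aa$ and $[D,a]=0$, then $a\in\C$.
\item[(S7)] The group $K_0(A)$ has finite rank.
\end{enumerate}
\end{Def}

\begin{Rem}
Conditions (S1)--(S3) come from \cite{Con96}. For closedness, connectedness and the spin condition, compare \cite[VI.4]{Con94} and \cite{LRV}. For functions acting on a vector bundle, (S4) says that the half-spinors have rank one, which is the multiplicity hypothesis of the spin$^c$ theorem in \cite{Con13}. Condition (S5) is Stokes' formula. Condition (S7) follows from Poincar\'e duality, in the form that the intersection pairing identifies $K_0(A)\otimes\Q$ with its dual. It is used only in Section \ref{Sec:Neg}. We need neither regularity nor orientability.
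\end{Rem}

\subsection{Frame algebras}

\begin{Def}
A \emph{frame algebra} is a unital pre-$C^*$-algebra $\Pp=\bigoplus_{m\in\Z}\Pp_m$, graded by a circle action, with $1\in\Pp_m\Pp_{-m}$ for all $m$, together with
\begin{itemize}
\item a faithful invariant tracial state $\tau$ on its closure;
\item a derivation $\db$ of degree $2$ such that $\tau\circ\db=0$.
\end{itemize}
We put $\partial x:=(\db x^*)^*$. The \emph{associated triple} has $\Aa=\Pp_0$, $H^\pm=L^2(\Pp_{\mp1},\tau)$ and
\[
D=\begin{pmatrix}0&-\partial\\ \db&0\end{pmatrix},\qquad J\xi=\pm\xi^*\quad(\xi\in\Pp_{\pm1}).
\]
\end{Def}

\begin{Def}\label{Def:Classical}
Let $\Omega$ be a closed connected $3$-manifold with a frame $X_1,X_2,X_3$ such that $X_3$ generates an action of $\T=\R/2\pi\Z$ and, for some function $\kappa$,
\[
[X_3,X_1]=2X_2,\qquad [X_3,X_2]=-2X_1,\qquad [X_1,X_2]=2\kappa X_3 .
\]
Take a $\T$-equivariant bundle of matrix algebras on $\Omega$ with an invariant $*$-connexion. A frame algebra is \emph{classical} if, for such data, $\Pp_m$ consists of the smooth sections of weight $m$, $\db$ is the covariant derivative along $\frac12(X_1-iX_2)$, and $\tau$ is the normalized integral of the fibrewise trace.
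\end{Def}

These relations are Cartan's structure equations. They say that $\Omega/\T$ is an oriented Riemannian $2$-orbifold of curvature $\kappa$, that $\Omega/\{\pm1\}$ is its bundle of oriented orthonormal frames, and that $D$ is its twisted Dirac operator.

\begin{Def}\label{Def:Cryst}
Let $\Gamma$ be a discrete cocompact subgroup of $\C\rtimes\T$, where
\begin{equation}\label{Eq:Law}
(b,\chi)(b',\chi')=(b+\chi^2b',\chi\chi').
\end{equation}
Let $\Bb$ be the algebra of rapidly decreasing series in the canonical unitaries $u_{(b,\chi)}$ of a twisted group algebra $C^*(\Gamma,\nu)$. Adjoin a unitary $v$ of degree one with
\[
v^*u_{(b,\chi)}v=\chi\,u_{(b,\chi)},\qquad \db v=0,\qquad \db u_{(b,\chi)}=b\,v^2u_{(b,\chi)} .
\]
A frame algebra is \emph{crystallographic} if it is $p\big(\bigoplus_m v^m\Bb\big)p$ with its canonical trace, where $p$ is a minimal projection in the span of the $u_{(0,\chi)}$ and is full in $\Bb$. It is \emph{irrational} if the commutator of $\nu$ has infinite order on the translation lattice $\{\chi=1\}$.
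\end{Def}

\section{The generalized crossed product of a surface}\label{Sec:GCP}

From now on we fix a noncommutative surface.

\begin{Prop}\label{Prop:Frame}
The surface is the triple associated to a frame algebra $\Pp$. The derivation $R:=[\partial,\db]$ vanishes on $\Aa$.
\end{Prop}

\begin{proof}
By (S3), the right module $H$ embeds in a multiple of $L^2(A,\tau)$, so $\tau$ is faithful. It follows that $H^\pm_\infty$ are orthogonal for $\langle\cdot,\cdot\rangle_\Aa$, that each has a finite frame, and that $\Aa$ acts on the left by adjointable maps. The phase of $D$ anticommutes with $\gamma$ and commutes with $\Aa$ modulo compact operators. Hence
\begin{equation}\label{Eq:Gamma}
\omega(\gamma a)=0\qquad(a\in\Aa).
\end{equation}
In particular, $\Aa$ acts faithfully on each of $H^\pm$.

By (S4), the completion $E$ of $H^-_\infty$ is a Hilbert bimodule over $A$. Let $P:=A\rtimes_E\Z$ be its generalized crossed product \cite{AEE}, and let $\Pp$ be the $*$-subalgebra generated by $\Pp_0=\Aa$ and $\Pp_1=H^-_\infty$. Extend $\tau$ by the gauge expectation. For $\xi,\eta\in\Pp_1$ we have $\tau(\xi\eta^*)=(J\xi|J\eta)=\tau(\eta^*\xi)$, so $\tau$ is a faithful trace on $P$. The map $J\xi\mapsto\xi^*$ is an isometric bimodule isomorphism $H^+_\infty\to\Pp_{-1}$. Products of frames of $H^\pm_\infty$ give, for every $m$, a finite \emph{isometric column} $\zeta=(\zeta_i)$ with $\zeta_i\in\Pp_m$ and $\sum\zeta_i^*\zeta_i=1$.

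Define $\db\colon\Pp_{-1}\to\Pp_1$ to be $D$. The signs in (S1) give $D\xi=-(\db\xi^*)^*$ on $\Pp_1$. The symmetry of $D$ then reads
\begin{equation}\label{Eq:Sym}
\tau\big(\db(x)y+x\,\db y\big)=0\qquad(x,y\in\Pp_{-1}).
\end{equation}
By the order one condition, $[D,a]$ acts on $\Pp_{-1}$ as left multiplication by an element $\db a\in\Pp_2$. This defines a derivation on $\Aa$ with $\db(ay)=\db(a)y+a\,\db y$. Comparing \eqref{Eq:Sym} for the pairs $(xa,y)$ and $(x,ay)$ gives $\db(xa)=\db(x)a+x\,\db a$. Thus $\db$ is a two-sided connexion.

We extend it along the lines of \cite{GG}. First, it extends to the tensor algebra $\bigoplus_{m\le0}\Pp_m$. For $y\in\Pp_m$ with $m>0$, the map $x\mapsto\db(yx)-y\,\db x$ is right $\Aa$-linear on $\Pp_{-m}$, so it is left multiplication by an element $\db y\in\Pp_{m+2}$. The Leibniz rule now holds for $yx$ whenever $x$ has sufficiently negative degree. Applying it to $yy'x$ gives the rule for all $y,y'$. Equation \eqref{Eq:Sym} says that $\tau\circ\db=0$.

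Finally, $\gamma[D,a][D,b]$ acts by $-\partial a\,\db b$ on $H^+$ and by $\db a\,\partial b$ on $H^-$. By (S5) and \eqref{Eq:Gamma},
\[
0=\tau(\db a\,\partial b-\partial a\,\db b)=\tau(a\,Rb).\qedhere
\]
\end{proof}

A bimodule endomorphism of $\Pp_m$ is left multiplication by an element of the centre $Z(\Aa)$. In particular, there is an automorphism $\sigma$ of $Z(\Aa)$ with $xz=\sigma^m(z)x$ for $x\in\Pp_m$.

\begin{Lem}\label{Lem:Sigma}
We have $\sigma^2=\mathrm{id}$.
\end{Lem}

\begin{proof}
Let $z=z^*\in Z(\Aa)$ and $y:=z-\sigma^2(z)$. Differentiating $za=az$ gives $y\,\db a=[a,\db z]$, so $\|\db(ya)\|_2\le C\|a\|_2$. Multiplying by an isometric column of degree $-1$ and using the compact resolvent of $D$, we see that $y$ acts compactly on $L^2(A)$.

If $y\ne0$, there is therefore a central projection $e\in\Aa$ such that $e\Aa$ is a matrix algebra. The $\sigma^j(e)\Aa$ are matrix algebras whose minimal projections are equivalent in $P$, hence have the same trace. So there are finitely many distinct $\sigma^j(e)$. Their sum is a central projection of $\Pp$. It is killed by every derivation, and equals $1$ by (S6). Thus $\Aa$ and $H$ are finite-dimensional, contrary to (S2).
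\end{proof}

Let $N$ be multiplication by $m$ on $\Pp_m$. We introduce the $*$-derivations
\[
X_1:=\db+\partial,\qquad X_2:=i(\db-\partial),\qquad X_3:=iN .
\]

\begin{Prop}\label{Prop:Cartan}
There are selfadjoint $\kappa,F\in Z(\Aa)$, with $\kappa$ central in $\Pp$, such that $R=\kappa N+\ad F$. Hence
\begin{equation}\label{Eq:Cartan}
[X_3,X_1]=2X_2,\qquad [X_3,X_2]=-2X_1,\qquad [X_1,X_2]=2\kappa X_3+\ad(2iF).
\end{equation}
\end{Prop}

\begin{proof}
The symmetric operator $R$ is an $\Aa$-bimodule map, so it acts on $\Pp_1$ by a selfadjoint $r\in Z(\Aa)$. Put $\kappa:=\frac12(r+\sigma r)$ and $F:=\frac14(r-\sigma r)$. By Lemma \ref{Lem:Sigma}, $\sigma\kappa=\kappa$ and $\sigma F=-F$. The derivations $R$ and $\kappa N+\ad F$ agree on $\Pp_0$ and $\Pp_1$, hence on $\Pp_{-1}$ and everywhere.
\end{proof}

Put $\Delta:=1-\sum_jX_j^2$. The following facts are proved in the appendix.

\begin{Prop}\label{Prop:Sobolev}
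The space $L^2(P)$ has an orthonormal basis of homogeneous elements $e_l\in\Pp$ with $\Delta e_l=\lambda_le_l$, and $\sum_l\lambda_l^{-s/2}\|e_l\|<\infty$ for some integer $s$. Let $W^k$ be the Sobolev space of order $k\in\Z$ defined by $\Delta^{1/2}$, with norm $\|\cdot\|_{(k)}$. Then:
\begin{enumerate}
\item[(i)] $\Pp^\infty:=\bigcap_kW^k$ is a Fr\'echet $*$-subalgebra of $P$ whose part of degree $m$ is $\Pp_m$. The $X_j$ have order one, and multiplications by $\Pp^\infty$ have order zero.
\item[(ii)] On $\Pp_{\pm1}$, the Sobolev norms are equivalent to those of $D$. If $x\in W^k$ is homogeneous and $\db x$ or $\partial x$ lies in $W^k$, then $x\in W^{k+1}$.
\end{enumerate}
\end{Prop}

Let $Z^\infty$ be the centre of $\Pp^\infty$. Let $\Mm$ be the space of derivations $\sum c_jX_j+\ad b$ with $c_j\in Z^\infty$ and $b\in\Pp^\infty$. Given a splitting $\R^3=V'\oplus V''$, we call the family $\alpha_{v'+v''}:=e^{v'\cdot X}e^{v''\cdot X}$ a \emph{chart}, and we write $\alpha(\psi):=\int\psi(v)\alpha_v\,dv$.

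\begin{Prop}\label{Prop:Flows}
\begin{enumerate}
\item[(i)] Each $v\cdot X$, $v\in\R^3$, generates a flow of $\tau$-preserving automorphisms of $\Pp^\infty$, $P$ and $P''$. Conjugation by these flows preserves $\Mm$.
\item[(ii)] In any chart, $\partial\alpha_v/\partial v_i=Y_i(v)\alpha_v$ for smooth families $Y_i(v)\in\Mm$ with $Y_i(0)=X_i$.
\item[(iii)] There is a neighbourhood $U$ of $0$ such that $\alpha(\psi)$ is bounded from $W^{-s}$ to $W^s$ for all $\psi\in C^\infty_c(U)$.
\end{enumerate}
\end{Prop}

\section{The centre of the frame bundle}\label{Sec:Centre}

An element of $P''$ fixed by all flows lies in $\ker(\Delta-1)$, so it is scalar by (S6). We refer to this as \emph{ergodicity}.

\begin{Lem}\label{Lem:Kernel}
Fix a chart, and let $\psi,\psi'\in C_c^\infty(U)$ be non-negative.
\begin{enumerate}
\item[(i)] We have $\Tr\big(\alpha(\psi')^*\alpha(\psi)\big)\ge0$.
\item[(ii)] After shrinking $U$, the formula $T(x\otimes y)(v):=x\,\alpha_v(y)$ defines a bounded operator $T\colon L^2(P)\otimes L^2(P)\to L^2(U,L^2(P))$.
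\item[(iii)] If $\tau'$ is a tracial state on $P$, then $\tau'\circ\alpha(\psi)$ extends to a normal trace on $P''$. If $P''$ is a factor, then $\tau'=\tau$.
\end{enumerate}
\end{Lem}

\begin{proof}
The series $k_\psi:=\sum_l\alpha(\psi)(e_l)\otimes\overline{e_l}$ converges absolutely in $P\otimes\overline P$. For $z=\sum x_i^*\otimes\overline{y_i}$, expanding $y_iy_j^*$ in the basis $(e_l)$ gives
\[
(\tau\otimes\bar\tau)(z^*k_\psi z)=\sum_{i,j}\tau\big(x_i\,\alpha(\psi)(y_iy_j^*)\,x_j^*\big)=\int\psi(v)\Big\|\sum_ix_i\alpha_v(y_i)\Big\|_2^2dv .
\]
This proves (ii), on taking $\psi\ge1$ near $0$. It also shows that $k_\psi\ge0$. The trace in (i) equals $(\tau\otimes\bar\tau)(k_{\psi'}k_\psi)$, which is non-negative.

The trace $\tau'\circ\alpha(\psi)$ is bounded for $\|\cdot\|_2$, hence normal. On a factor it equals $(\int\psi)\tau$. Letting $\psi$ tend to the Dirac mass gives $\tau'=\tau$.
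\end{proof}

The centre-valued trace $\E_Z$ of $P''$ commutes with the flows, so it maps $\Pp^\infty$ onto $Z^\infty$. Thus $Z^\infty$ is norm dense in $Z(P)$ and weakly dense in $Z(P'')$. Write $Z(P)=C(\Omega)$. Let $\mu$ be the measure on $\Omega$ given by $\tau$, and put $\tau_w:=w\circ\E_Z$ for $w\in\Omega$.

\begin{Prop}\label{Prop:Manifold}
The space $\Omega$ is a closed connected manifold with $C^\infty(\Omega)=Z^\infty$. The $X_j$ act as vector fields which span its tangent spaces, and $\mu$ is a smooth positive density.
\end{Prop}

\begin{proof}
Projections of $Z(P)$ are fixed by the flows, so $\Omega$ is connected. Let $T_w$ be the span of the functionals $w\circ X_j$ on $Z^\infty$. It contains $w\circ Y$ for all $Y\in\Mm$. By Proposition \ref{Prop:Flows}(i), its dimension $k$ is constant along the flows.

Fix $w$ and put $\varphi(v,v'):=w\circ\alpha_v\circ\alpha_{v'}^{-1}$. We claim that $\varphi$ maps each neighbourhood of $0$ onto a neighbourhood of $w$. Take a non-zero $\psi\ge0$ supported close to $0$. The map $\alpha(\psi)\colon L^2(P)\to P$ is compact. Hence the measure $w'\circ\alpha(\psi)$ has a density in $L^2(\mu)$ which depends continuously on $w'$. For $w'$ near $w$, this density is not orthogonal to that of $w\circ\alpha(\psi)$. The supports of the two measures then meet, which proves the claim.

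Choose real $z=(z_1,\dots,z_k)$ in $Z^\infty$ dual to a basis of $T_w$. Then $z\circ\varphi$ is a submersion near $0$. All partial derivatives of $\varphi$ lie in the $k$-dimensional space $T_{\varphi(v,v')}$. So on a fixed neighbourhood of $0$, every $f\circ\varphi$ with $f\in Z^\infty$ is a smooth function of $z\circ\varphi$. Since $Z^\infty$ separates points, $z$ is a local coordinate system at $w$, and $Z^\infty$ consists of smooth functions in these coordinates.

Conversely, a smooth function $f$ has $\Delta^jf\in L^2$ for all $j$, so $f\in Z^\infty$. Finally, $\mu$ is invariant under vector fields which span the tangent spaces, so it is a smooth positive density.
\end{proof}

\begin{Prop}\label{Prop:Point}
If $P$ has a non-zero finite-dimensional representation, then $\Pp$ is classical.
\end{Prop}

\begin{proof}
Let $n$ be the least dimension of such a representation, and let $I$ be the intersection of the kernels of those of dimension $n$. The ideal $I$ is invariant under the flows, and $P/I$ has a tracial state. By Lemma \ref{Lem:Kernel}(iii), a non-zero normal trace vanishes on $I$. The weak closure of $I$ is thus cut out by an invariant central projection different from $1$, and ergodicity gives $I=0$.

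So $P$ is $n$-homogeneous, and is the section algebra of a bundle of $n\times n$ matrix algebras over $\Omega$ \cite{Fel}. Choose $x_1,\dots,x_{n^2}\in\Pp^\infty$ forming a basis of the fibre at $w$. The Gram matrix $\E_Z(x_i^*x_j)$ is smooth, so every $x\in\Pp^\infty$ has smooth coordinates in this basis near $w$. This makes the bundle smooth, with $\Pp^\infty$ as its smooth sections.

The circle has no fixed point in $\Omega$, since a matrix algebra cannot have non-zero elements of every degree. Restricting sections of weight $\pm1$ to finitely many slices, which have dimension $\dim\Omega-1$, we see that $|D|$ has $O(\lambda^{\dim\Omega-1})$ eigenvalues below $\lambda$. By (S2), $\dim\Omega=3$. The $X_j$ therefore form a frame of $\Omega$, and their action on $\Pp^\infty$ defines an invariant $*$-connexion. The structure equations follow from \eqref{Eq:Cartan}.
\end{proof}

\begin{Prop}\label{Prop:Large}
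If $\dim\Omega\ge2$, then $\Pp$ is classical.
\end{Prop}

\begin{proof}
Fix $w\in\Omega$, and suppose first that $\dim\Omega=2$. Some non-zero real combination $Y$ of the $X_j$ vanishes at $w$. Its flow $\beta$ preserves $\tau_w$, and so acts on the von Neumann algebra $P_w$ generated by $P$ on $L^2(P,\tau_w)$. We show that the generator of $\beta$ has compact resolvent on this space.

Let $x_1,\dots,x_n\in\Pp^\infty$ be orthonormal for $\tau_w$, with $\tau_w(|Yx_i|^2)\le\lambda^2$ and $\lambda$ large. Use the chart $\alpha_{v,t}=e^{v\cdot X}e^{tY}$, where $v$ ranges over a complementary plane. Let $\chi$ be the indicator function of the $\eps$-ball about $w$, and put $z:=\sum_i\chi x_i^*\otimes\chi x_i$. As $\eps\to0$,
\[
\|z\|^2=\sum_{i,j}|\tau(\chi x_i^*x_j)|^2=(n+o(1))\,\mu(\chi)^2\le Cn\eps^4 .
\]
For $|v|\le c\eps$ and $|t|\le1/(2\lambda)$, we have $\mu(\chi\,\alpha_{v,t}(\chi))\ge c\eps^2$ and $\operatorname{Re}\tau_w(x_i^*\beta_tx_i)\ge\frac12$. Hence $|\tau(Tz(v,t))|\ge cn\eps^2$ for small $\eps$. Since $Tz(v,t)$ is supported by $\chi$, this gives $\|Tz(v,t)\|_2^2\ge cn^2\eps^2$. Integrating and using Lemma \ref{Lem:Kernel}(ii), we find
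\[
c\,n^2\eps^4/\lambda\le\|Tz\|^2\le Cn\eps^4,
\]
with constants independent of the $x_i$. So $n\le C\lambda$. As $\Pp^\infty$ is a core for the generator, its resolvent is compact.

The fixed algebra of $\beta$ in $P_w$ is therefore finite-dimensional. If $q$ is one of its minimal projections, then $\beta$ is ergodic on $qP_wq$. The eigenspaces there are spanned by unitaries, and the eigenvalues form a discrete subgroup of $\R$. So $qP_wq$ is generated by one unitary. Thus $1\in P_w$ is a finite sum of abelian projections, and $P$ has a non-zero subhomogeneous quotient.

If $\dim\Omega=3$, the same estimate without the variable $t$ reads $cn^2\eps^6\le Cn\eps^6$, so $P_w$ is finite-dimensional. In both cases Proposition \ref{Prop:Point} applies.
\end{proof}

\begin{Lem}\label{Lem:Schur}
If $\dim\Omega\le1$, then $Z(\Aa)=\C$, so that $R=\kappa N$ with $\kappa\in\R$. If moreover $\kappa\ne0$, then $P''$ is a factor.
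\end{Lem}

\begin{proof}
Suppose that $z\in Z^\infty$ is real, non-constant and of degree zero. Then $\db z\ne0$ by (S6). At a point where $\db z$ does not vanish, we have $dz\neq0$ and $X_3z=0$, while $X_3(\db z)=2i\,\db z\ne0$. This forces $\dim\Omega\ge2$. Hence the $\sigma$-invariant elements of $Z(\Aa)$ are scalar.

Now let $y\in Z(\Aa)$ be selfadjoint and non-zero with $\sigma y=-y$. Then $y^2$ is a non-zero scalar, and $0=\db(y^2)=2y\,\db y$. By (S6), $y$ is scalar, which is absurd. So $Z(\Aa)=\C$.

If $\kappa\ne0$, the $X_j$ span a perfect Lie algebra. Vector fields which preserve a density on a circle commute, so $\Omega$ is a point.
\end{proof}

\section{Flat surfaces}\label{Sec:Flat}

\begin{Prop}\label{Prop:Flat}
If $R=0$, then $\Pp$ is crystallographic.
\end{Prop}

\begin{proof}
The flows of $X_1$ and $X_2$ commute and define an action of $\R^2$ on $P''$. Its spectrum is invariant under rotations. The operator $-\partial\db$ has the same non-zero eigenvalues on $\Pp_m$ and on $\Pp_{m+2}$, so it has a least non-zero eigenvalue on $L^2(P)$. Hence, for some $r>0$, the spectrum of the action contains the circle of radius $r$ and misses the punctured open disc of that radius.

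We first find an invariant unitary of non-zero degree. Take $x\ne0$ in $P''$ with spectrum in an $\eps$-disc centred on this circle. Let $x_1,\dots,x_n$ be gauge translates of $x$ such that the centres of their discs have mutual distances in $(2\eps,r-2\eps)$. For small $\eps$, we may take $n$ arbitrarily large. If $i\ne j$, the spectrum of $x_i^*x_j$ lies in the punctured disc, so $x_i^*x_j=0$. Each $x_ix_i^*$ has spectrum $\{0\}$. These elements are invariant, non-zero and mutually orthogonal, so the fixed algebra of $\R^2$ is infinite-dimensional.

The homogeneous elements of this fixed algebra are eigenvectors of $\Delta$ and lie in $\Pp$. Those of degree zero are scalar. It is therefore generated by one unitary $u\in\Pp_k$ with $k\ge1$.

Grade $M_k(\Pp)$ by giving the matrix unit $e_{ij}$ degree $i-j$, and let $\Bb$ be its part of degree zero. The unitary $v:=\sum_{i<k}e_{i+1,i}+ue_{1k}$ has degree one and is killed by $\db$ and $\partial$. So $M_k(\Pp)=\bigoplus_mv^m\Bb$.

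On $L^2(\Bb)$, the operator $v^{-2}\db$ is normal, with adjoint $-v^2\partial$ and with compact resolvent. It commutes with $a\mapsto v^*av$. Hence $L^2(\Bb)$ is the sum of the finite-dimensional spaces
\[
\Bb_{(b,\chi)}:=\{a\in\Bb:\ \db a=b\,v^2a,\ v^*av=\chi a\},
\]
on which $\partial a=-\bar b\,v^{-2}a$. The Leibniz rule gives $\Bb_g\Bb_h\subseteq\Bb_{gh}$ and $\Bb_g^*=\Bb_{g^{-1}}$ for the law \eqref{Eq:Law}. The spaces with $b=0$ add up to the scalar diagonal matrices, which $v$ permutes cyclically. So $\Bb_{(0,1)}=\C$.

As for ergodic actions of abelian groups \cite{OPT}, it follows that each non-zero $\Bb_g$ is spanned by a unitary $u_g$, and that these $g$ form a group $\Gamma$. The function $b$ is proper on $\Gamma$, so $\Gamma$ is discrete. If $\Gamma$ were not cocompact, then $|D|$ would have $O(\lambda)$ eigenvalues below $\lambda$, contrary to (S2). By Proposition \ref{Prop:Sobolev}, $\Bb$ consists of the rapidly decreasing series in the $u_g$. Finally, $\Pp$ is the corner cut out by $p=e_{11}$, and $p$ is full because $1\in\Pp_m\Pp_{-m}$ for all $m$.
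\end{proof}

\section{Negative curvature}\label{Sec:Neg}

Throughout this section we assume that $\dim\Omega\le1$ and $\kappa<0$, and we derive a contradiction. By Lemmas \ref{Lem:Schur} and \ref{Lem:Kernel}(iii), $Z(\Aa)=\C$ and $\tau$ is the only tracial state on $P$.

The $X_j$ span $\mathfrak{sl}_2(\R)$ and $\Delta$ is essentially selfadjoint. By Nelson's theorem \cite{Nel}, and since $e^{2\pi X_3}=1$, the flows integrate to an action $\alpha$ of $G=SL_2(\R)$. The gauge circle is $\T=SO(2)$. For $v\in\R^2$ we write $\alpha_v=e^{v_1X_1+v_2X_2}$.

\subsection{A Riemann--Roch formula}

Let $\Pi_m$ be the projection onto the kernel of $\db$ in $L^2(\Pp_{-m})$, and let $d_m$ be its rank. The next proof adapts the computation of dimensions of spaces of automorphic forms in \cite{Lan}.

\begin{Lem}\label{Lem:Growth}
We have $d_m=O(m)$, and $d_m\ge cm$ for all large even $m$.
\end{Lem}

\begin{proof}
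For $\psi\in C_c^\infty(G)$ the operator $\alpha(\psi)$ is smoothing. Put $\Theta(\psi):=\Tr\alpha(\psi)$. The proof of Lemma \ref{Lem:Kernel}(i) applies to such functions. Letting $\psi'$ tend to the Dirac mass, we see that $\Theta$ is a positive Radon measure on $G$. It is invariant under conjugation. It is uniformly bounded on the translates of a compact set, because $|\Tr(\alpha_g\alpha(\psi))|$ is at most the trace norm of $\alpha(\psi)$.

We claim that $\Theta(\T)>0$. For a bump function $\phi\geq0$ on the unit disc, put
\[
\phi_\eps(e^{v\cdot X}e^{tX_3}):=\eps^{-1}\phi(v/\eps)e^{-it}.
\]
If $x\in\Pp_1$ and $\|x\|_{(1)}\le\|x\|_2/(2\eps)$, then $\|\alpha(\phi_\eps)x\|_2\ge c\eps\|x\|_2$. With $n(\lambda)$ the counting function of $|D|$ on $H^-$, this gives
\[
\Theta(\phi_\eps^**\phi_\eps)=\|\alpha(\phi_\eps)\|_{HS}^2\ge c\,\eps^2n(c/\eps).
\]
By (S2), the right side does not tend to zero. The functions $\phi_\eps^**\phi_\eps$ are uniformly bounded and their supports shrink to $\T$, so the claim follows. The set $\T\setminus\{\pm1\}$ has uncountably many disjoint conjugates, so it is $\Theta$-null. Hence $\Theta(\{\pm1\})>0$.

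The kernel of $\db$ in $\Pp_{-m}$ consists of the highest weight vectors of the discrete series of highest weight $-m$. Let $f_m$ be the conjugate of the normalized matrix coefficient of such a vector. Then $|f_m(g)|=\cosh(r(g)/2)^{-m}$, where $r(g)$ is the displacement of the origin of the hyperbolic plane. For $m\ge3$ this function is integrable, both for Haar measure and for $\Theta$. The orthogonality relations give $\Pi_m=c_0(m-1)\alpha(f_m)$ with $c_0>0$. Convolving with an approximate identity and passing to the limit, we get $d_m=c_0(m-1)\int f_m\,d\Theta$. By dominated convergence,
\[
d_m=c_0(m-1)\big(\Theta(\{1\})+(-1)^m\Theta(\{-1\})+o(1)\big).\qedhere
\]
\end{proof}

For projections $e,f\in M_n(\Aa)$, let $i_m(e,f)$ be the index of
\[
x\mapsto e(\db x)f,\qquad eM_n(\Pp_{-m})f\longrightarrow eM_n(\Pp_{2-m})f .
\]
For $m=1$ this is the intersection form $\langle[e],[f]\rangle$ on $K_0(A)$. Let $\vartheta$ be the automorphism of $K_0(A)$ given by tensoring on the right with $\Pp_{-1}$. Left multiplication by an isometric column of degree $m-1$ commutes with $\db$ up to a bounded operator. Hence
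\begin{equation}\label{Eq:Index}
i_m(e,f)=\langle\vartheta^{m-1}[e],[f]\rangle .
\end{equation}
We extend $\tau$ to matrices by the unnormalized trace.

\begin{Lem}\label{Lem:RR}
As $t\uparrow1$, we have $\sum_{m\ge1}i_m(e,f)t^m\big/\sum_{m\ge1}d_mt^m\to\tau(e)\tau(f)$.
\end{Lem}

\begin{proof}
For $y\in\Pp_{2-m}$ we have $\|\partial y\|_2^2=\|\db y\|_2^2+|\kappa|(m-2)\|y\|_2^2$. So for large $m$, the closure of $\db$ in degree $-m$ is onto, and
\begin{equation}\label{Eq:Gap}
\|(1-\Pi_m)x\|_2\le Cm^{-1/2}\|\db x\|_2 .
\end{equation}

Let $q$ be the projection $x\mapsto exf$. The operator $q\db q+(1-q)\db(1-q)$ differs from $\db$ by an operator bounded uniformly in $m$. It is therefore onto for large $m$, and its kernel projection $\Pi'_m$ satisfies the analogue of \eqref{Eq:Gap}. Thus $\|\Pi_m'-\Pi_m\|=O(m^{-1/2})$, where $\Pi_m$ acts entrywise. We obtain
\begin{equation}\label{Eq:Toeplitz}
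i_m(e,f)=\Tr(q\Pi_m')=\Tr(q\Pi_m)+O(m^{1/2}).
\end{equation}
By Lemma \ref{Lem:Growth}, $\sum d_mt^m$ is comparable to $(1-t)^{-2}$, so errors of size $O(m^{1/2})$ are negligible.

Write $\ell_x$ and $r_y$ for left and right multiplication. Fix an ultrafilter along which $t\uparrow1$, and for $x,y\in P$ put
\[
B(x,y):=\lim\ \sum_mt^m\Tr(\Pi_m\ell_xr_y)\Big/\sum_mt^md_m .
\]
This is non-negative for $x,y\ge0$. For $x\in\Pp_j$, inequality \eqref{Eq:Gap}, applied to $x$ and to $x^*$, gives $\|\Pi_{m-j}\ell_x-\ell_x\Pi_m\|=O(m^{-1/2})$. The same holds for $r_x$. A fixed shift of $m$ does not affect the limit. Hence $B(\cdot,y)$ is a trace on $P$ for positive $y\in\Aa$, and so is $B(1,\cdot)$. By uniqueness of the trace, $B(x,y)=\tau(x)\tau(y)$ for $x,y\in\Aa$. Inserting this in \eqref{Eq:Toeplitz} completes the proof.
\end{proof}

\begin{Cor}\label{Cor:Discrete}
The group $\tau(K_0(A))$ is discrete in $\R$.
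\end{Cor}

\begin{proof}
By (S7), we may choose a non-zero multiple $Q\in\Z[t]$ of $\det(1-t\vartheta)$, computed on $K_0(A)\otimes\Q$. By \eqref{Eq:Index},
\[
Q_e(t):=Q(t)\sum_{m\ge1}i_m(e,1)t^m
\]
is a polynomial with integer coefficients. By Lemma \ref{Lem:RR}, $Q_e(t)/Q_1(t)\to\tau(e)$. If $Q_1$ vanishes to order $j$ at $t=1$, then $\tau(e)=Q_e^{(j)}(1)/Q_1^{(j)}(1)$. The denominator does not depend on $e$.
\end{proof}

\subsection{Projections of bounded energy}

The following quantity measures how much mass can be concentrated at scale $\eps$:
\[
\eta(\eps):=\sup\Big\{\Big\|\int_{|v|\le\eps}\alpha_v(h)\,dv\Big\|:\ h\in A,\ h\ge0,\ \tau(h)\le1\Big\}.
\]
It increases with $\eps$. On an ordinary surface it does not tend to zero. The next lemma is an analogue of Wiener's criterion for atoms.

\begin{Lem}\label{Lem:Wiener}
We have $\eta(\eps)\to0$ as $\eps\to0$.
\end{Lem}

\begin{proof}
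Use the chart $\alpha_ve^{tX_3}$. Let $T_\eps$ be the operator $T$ followed by restriction to $\{|v|\le\eps,\ |t|\le t_0\}$, for a small fixed $t_0$. Suppose that the lemma fails. Taking $y=h^{1/2}$, we find $x_\eps,y_\eps$ in the unit ball of $L^2(P)$ such that $f_\eps:=T_\eps(x_\eps\otimes y_\eps)$ has norm at least $c$.

For $j\in\Z$, define an operator $S_{j,\eps}$ on $L^2(P)$ by
\[
\tau(x\,S_{j,\eps}y)=\big(e^{ijt}f_\eps\,\big|\,T_\eps(x\otimes y)\big).
\]
Its Hilbert--Schmidt norm is at most $\|T\|^2$, and $\|S_{0,\eps}\|\ge c^2$.

Let $\xi\in\Pp_m$, and write $\alpha_v(\xi)-\xi=\sum_lb_l(v)e_l$. Then $|b_l(v)|\le C|v|\lambda_l^{-s/2}$, and
\[
e^{-imt}T_\eps(x\otimes\xi y)-T_\eps(x\xi\otimes y)=\sum_lb_l\,T_\eps(xe_l\otimes y).
\]
The right side has norm at most $C\eps\|x\|_2\|y\|_2$. Therefore $\|S_{j+m,\eps}\,\xi-\xi S_{j,\eps}\|\le C\eps$.

Pass to an ultrapower of the representation $L^2(P)$ as $\eps\to0$. We obtain operators $S_j$ with uniformly bounded Hilbert--Schmidt norms, such that $S_0\ne0$ and $S_{j+m}\xi=\xi S_j$ for $\xi\in\Pp_m$. The $S_j^*S_j$ satisfy the same relation. Let $L_0$ be the top eigenspace of $S_0^*S_0$. Then $L_m:=\Pp_mL_0$ is non-zero and lies in the eigenspace of $S_m^*S_m$ for the same eigenvalue. So $\dim L_m\le d$ for some $d$ independent of $m$.

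For $x\in\Pp_j$ and $y\in\Pp_{-j}$ we have $\Tr_{L_m}(yx)=\Tr_{L_{m+j}}(xy)$. Take a limit point of the states $\sum_{m=0}^M\Tr_{L_m}\big/\sum_{m=0}^M\dim L_m$ on $A$, and compose it with the gauge expectation. The result is a tracial state on $P$, so it equals $\tau$. As $\tau$ is faithful, $\Aa$ satisfies the polynomial identities of $M_d(\C)$. But a semiprime algebra with a polynomial identity whose centre is a field is finite-dimensional over that field \cite{Row}. Since $Z(\Aa)=\C$, this contradicts (S2).
\end{proof}

Fix $m$ and $n$, and consider the linking algebra
\[
\Bb:=\begin{pmatrix}M_n(\Pp_0)&M_n(\Pp_m)\\ M_n(\Pp_{-m})&M_n(\Pp_0)\end{pmatrix},
\]
with $C^*$-closure $B$. The upper left corner identifies $K_0(B)$ with $K_0(A)$, compatibly with $\tau$. Under this identification, $[\operatorname{diag}(0,e)]=\vartheta^m[e]$. We now use mollification as in the degree theory of \cite{SU,BN}. Lemma \ref{Lem:Wiener} makes it uniform on bounded sets of $W^1$.

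\begin{Lem}\label{Lem:Classes}
To each projection $p\in B''$ with entries in $W^1$ one can attach a class $[p]\in K_0(B)$ such that:
\begin{enumerate}
\item[(i)] $[p]$ is the usual class if $p\in\Bb$;
\item[(ii)] $[p]$ is the class of a projection in $B$ of trace $\tau(p)$;
\item[(iii)] if $p_j\to p$ in $L^2$ and $\sup_j\|p_j\|_{(1)}<\infty$, then $[p_j]=[p]$ for large $j$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $x^\eps$ be the mean of $\alpha_v(x)$ over the disc $|v|\le\eps$. This operation commutes with the gauge action, so it preserves $\Bb$. The norm of a positive matrix is at most the sum of the norms of its diagonal entries. Hence
\begin{equation}\label{Eq:Moll}
\|x^\eps\|^2\le\|(x^*x)^\eps\|\le C\eps^{-2}\eta(\eps)\|x\|_2^2 ,
\end{equation}
and $x\mapsto x^\eps$ maps $L^2(B)$ continuously into $B$.

The $v$-derivatives of $\alpha_v(x)$ are combinations of the $\alpha_v(X_jx)$ with bounded scalar coefficients. Moreover $\sum_j|X_jx|^2\in\Bb$ for $x\in\Bb$. The Poincar\'e inequality on the disc, for vector-valued functions, gives
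\[
0\le(x^*x)^\eps-(x^\eps)^*x^\eps\le C\int_{|v|\le\eps}\alpha_v\Big(\sum_j|X_jx|^2\Big)dv\le C\eta(\eps)\|x\|_{(1)}^2 .
\]
By approximation, the resulting bound holds for $x=p$. It reads
\[
\|p^\eps-(p^\eps)^2\|\le C\eta(\eps)\|p\|_{(1)}^2 .
\]

By Lemma \ref{Lem:Wiener}, this is at most $\frac18$ for all $\eps\le\eps_0$, where $\eps_0$ depends only on a bound for $\|p\|_{(1)}$. Let $q_\eps\in B$ be the spectral projection of $p^\eps$ for $[\frac12,1]$. It is norm continuous in $\eps\in(0,\eps_0]$, and we put $[p]:=[q_\eps]$. As $\eps\to0$, we have $\|q_\eps-p^\eps\|\to0$. Also $p^\eps\to p$ in $L^2$, and in norm if $p\in\Bb$. This proves (i) and (ii). For (iii), apply \eqref{Eq:Moll} to $p_j-p$ at a common $\eps_0$.
\end{proof}

\begin{Prop}\label{Prop:Neg}
The case $\dim\Omega\le1$, $\kappa<0$ does not occur.
\end{Prop}

\begin{proof}
By Corollary \ref{Cor:Discrete}, there is a projection $e\in M_n(\Aa)$ whose trace is least among those of all non-zero projections in matrix algebras over $A$. By Lemmas \ref{Lem:Growth} and \ref{Lem:RR}, the sequence $i_m(e,e)$ is not bounded above. We shall show that it is periodic.

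On $eM_n(\Pp)e$, consider the derivations $\nabla x:=e(\partial x)e$ and $\bar\nabla x:=e(\db x)e$. They satisfy $\tau\circ\bar\nabla=0$ and
\[
[\nabla,\bar\nabla]=\kappa N+\ad\rho,\qquad\rho:=e[\partial e,\db e]e .
\]
Choose $m\ge1$ with $i_m(e,e)>0$. There is then a non-zero $\xi\in eM_n(\Pp_{-m})e$ with $\bar\nabla\xi=0$; it is smooth by Proposition \ref{Prop:Sobolev}(ii). For $\delta>0$, put
\[
w:=\begin{pmatrix}\delta e\\ \xi\end{pmatrix},\qquad g:=w^*w,\qquad p_\delta:=wg^{-1}w^*\in\Bb,
\]
where $g$ is inverted in $eM_n(\Aa)e$. The partial isometry $wg^{-1/2}$ shows that $[p_\delta]=[e]$.

Since $\bar\nabla w=0$, we have $\nabla p_\delta=(1-p_\delta)(\nabla w)g^{-1}w^*$. Expanding the identity $\tau\big(\bar\nabla(g^{-1}w^*\nabla w)\big)=0$ gives
\begin{align*}
\|\nabla p_\delta\|_2^2&=\tau\big(g^{-1}(\nabla w)^*(1-p_\delta)\nabla w\big)=\tau\big(g^{-1}w^*[\nabla,\bar\nabla]w\big)\\
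&=\tau\big(p_\delta\operatorname{diag}(\rho,\rho+|\kappa|m)\big)-\tau(\rho).
\end{align*}
This is bounded independently of $\delta$. As $p_\delta$ is selfadjoint, the $p_\delta$ are bounded in $W^1$.

As $\delta\to0$, the $p_\delta$ converge in $L^2$ to $\operatorname{diag}(p',p'')$, where $p'\le e$ is the kernel projection of $\xi$ and $p''\le e$ is its range projection. Both lie in $W^1$. Since $\tau(p')<\tau(e)$, Lemma \ref{Lem:Classes}(ii) and the choice of $e$ give $p'=0$. Then $\tau(p'')=\tau(e)$, so $p''=e$. Lemma \ref{Lem:Classes}(iii) now yields $[e]=\vartheta^m[e]$. By \eqref{Eq:Index}, the sequence $i_j(e,e)$ is periodic, a contradiction.
\end{proof}

\section{Main results}\label{Sec:Main}

\begin{Th}\label{Thm:Main}
Every noncommutative surface is the triple associated to a frame algebra which is either classical, or crystallographic and irrational.
\end{Th}

\begin{proof}
Let $\Pp$ be as in Proposition \ref{Prop:Frame}, and suppose that it is not classical. By Proposition \ref{Prop:Point}, $P$ has no non-zero finite-dimensional representation. By Proposition \ref{Prop:Large} and Lemma \ref{Lem:Schur}, $\dim\Omega\le1$ and $R=\kappa N$ with $\kappa\in\R$. Proposition \ref{Prop:Neg} gives $\kappa\ge0$.

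If $\kappa>0$, the $X_j$ span $\mathfrak{su}(2)$, and the flows integrate to an ergodic action of $SU(2)$ on $P''$. Wassermann \cite{Was} proved that a von Neumann algebra with such an action is of type I. The finite factor $P''$ would then be a matrix algebra, which is impossible.

So $\kappa=0$, and $\Pp$ is crystallographic by Proposition \ref{Prop:Flat}. If it were not irrational, then $v$ and the unitaries of a sublattice of finite index would generate a commutative subalgebra of finite index in $M_k(P)$. Then $P$ would be subhomogeneous, which is again impossible.
\end{proof}

\begin{Cor}\label{Cor:Main}
If a noncommutative surface is not classical, then $A$ is Morita equivalent to $A_\theta\rtimes\Z/k$ for the standard action, with $\theta\notin\Q$ and $k\in\{1,2,3,4,6\}$. In particular $A$ is simple, and $(K_0(A),K_1(A))$ is one of
\[
(\Z^2,\Z^2),\quad(\Z^6,0),\quad(\Z^8,0),\quad(\Z^9,0),\quad(\Z^{10},0).
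\]
\end{Cor}

\begin{proof}
The algebra $A$ is a full corner of $C^*(\Gamma,\nu)$. The map $(b,\chi)\mapsto(b,\chi^2)$ sends $\Gamma$ to the group of direct Euclidean motions. It is injective unless $\Gamma$ contains the central element $z=(0,-1)$.

In that case, normalize $u_z$ to be a symmetry. It commutes or anticommutes with each $u_g$. It is not central, because the full projection $p$ lies under one of its two spectral projections. Hence $\frac12(1+u_z)$ is full. Its corner is a twisted algebra of $\Gamma'/\langle z\rangle$, where $\Gamma'\subseteq\Gamma$ has index two.

In either case, $A$ is Morita equivalent to a twisted algebra of a wallpaper group $\Z^2\rtimes\Z/k$ with $k\in\{1,2,3,4,6\}$. The second integral homology of this group is $\Z$, so its second cohomology with coefficients in $\T$ is a circle. The cocycles which define $A_\theta\rtimes\Z/k$, $\theta\in\R$, form a non-trivial one-parameter subgroup of this circle, and therefore exhaust it. Irrationality of $\nu$ gives $\theta\notin\Q$. These crossed products are simple, and their $K$-groups for $k>1$ are computed in \cite{ELPW}.
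\end{proof}

Since $A$ has finite-dimensional representations in the classical case, the two cases exclude each other.

\section{Examples}\label{Sec:Ex}

\begin{Ex}
Suppose that $\Aa$ is commutative and that its left and right actions agree. Then $E$ is a line bundle and $P$ is commutative. So the matrix bundle has rank one and the circle acts freely on $\Omega$. Theorem \ref{Thm:Main} returns a closed Riemannian spin surface with its Dirac operator.
\end{Ex}

\begin{Ex}
If $\Gamma\subseteq\C$ is a lattice of translations and $p=1$, Definition \ref{Def:Cryst} gives the usual triple on the noncommutative torus, with $D^+$ equal to multiplication by $b$ on $\ell^2(\Gamma)$. Adding rotations gives the noncommutative versions of the four flat orbifolds with cone orders $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$.
\end{Ex}

\begin{Rem}
The spectral triples on quantum $2$-spheres in \cite{DS,DLPS} each give up an axiom. The first has spectral dimension zero, and the second satisfies the commutation relations in (S1) only modulo compact operators. Corollary \ref{Cor:Main} shows that one of the conditions of Definition \ref{Def:Surface} must fail for every algebra which has the $K$-theory of the sphere and is not subhomogeneous.
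\end{Rem}

\begin{Rem}
Closedness cannot simply be omitted from Theorem \ref{Thm:Main}. An inner fluctuation replaces $\db$ by $\db+\ad a$ with $a\in\Pp_2$, and adds $\ad(\partial a+\db a^*-[a^*,a])$ to $R$. On an irrational torus, the resulting triple is in general not flat. We do not know whether the conclusion of Corollary \ref{Cor:Main} about the algebra persists when closedness is replaced by regularity and orientability.
\end{Rem}

\section{Appendix}

\subsection{Sobolev spaces}

\begin{proof}[Proof of Proposition \ref{Prop:Sobolev}]
For $x\in\Pp$, let $|x|_k^2$ be the sum of the $\|X_{j_1}\cdots X_{j_l}x\|_2^2$ with $l\le k$. Let $\mathfrak D_k$ be the span of the operators $x\mapsto a(X_{j_1}\cdots X_{j_l}x)b$ with $l\le k$ and $a,b\in\Pp$. By \eqref{Eq:Cartan}, reordering a word of length $k$ in the $X_j$ changes it by an element of $\mathfrak D_{k-1}$. The $X_j$ are skew-symmetric, so integration by parts gives
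\[
\big|\,|x|_k^2-(x|\Delta^kx)\big|\le C|x|_k|x|_{k-1}.
\]
By induction, $|x|_k^2$ and $(x|\Delta^kx)$ are equivalent. On $\Pp_{\pm1}$, the operator $\Delta-4D^2$ is multiplication by an element of $\Aa$. The same argument shows that $|x|_k$ is equivalent there to $\|(1+D^2)^{k/2}x\|$.

Define Sobolev spaces in each degree by completion and duality. Left multiplication $\zeta$ by an isometric column makes $\Pp_m$ a retract of $(H^+_\infty)^n$ for all these norms. So $\Pp_m$ is complete. Moreover, the Friedrichs extension of $\Delta$ on $L^2(\Pp_m)$ has compact resolvent and a polynomially bounded counting function. The operator $4D^2\zeta-\zeta\Delta$ has order one. Bootstrapping in the Sobolev scale of $D$ shows that the eigenvectors of $\Delta$ lie in $\Pp_m$. Likewise $D\zeta-\zeta\db$ has order zero, which gives (ii) for $\db$. The statement for $\partial$ follows by applying the involution.

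It remains to obtain bounds uniform in $m$. By the closed graph theorem, the inclusion of the Fr\'echet space $\Aa$ in $A$ is continuous. Let $(f_l)$ be the eigenbasis in degree zero, with eigenvalues $\mu_l$. We can then choose $k$ such that $\sum\mu_l^{-k}\|f_l\|^2<\infty$. For $x,y\in\Pp_m$,
\[
x^*y=\sum_l\mu_l^{-k}\big(f_l\,|\,\Delta^k(x^*y)\big)f_l,\qquad
\big|\big(f_l\,|\,\Delta^k(x^*y)\big)\big|\le C\|f_l\|\,|x|_{2k}|y|_{2k}.
\]
The inequality follows from the Leibniz rule, with $C$ independent of $m$.

Let $x_1,\dots,x_n\in\Pp_m$ be orthonormal eigenvectors with eigenvalues at most $\lambda$. The last display shows that the matrix $(x_i^*x_j)\in M_n(A)$ has norm at most $C\lambda^{2k}$. Hence
\[
n\le\Big\|\sum_ix_ix_i^*\Big\|\le C\lambda^{2k}.
\]
Since $\Delta\ge1+m^2$ on $\Pp_m$, both the counting function on $L^2(P)$ and the norms $\|e_l\|$ are polynomially bounded. This gives $s$ and the embedding $W^s\subseteq P$. Statement (i) now follows from the Leibniz rule.
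\end{proof}

\subsection{Flows and smoothing}

\begin{proof}[Proof of Proposition \ref{Prop:Flows}]
Let $X=v\cdot X$. Then $[\Delta^k,X]\in\mathfrak D_{2k}$, so $|(x|[\Delta^k,X]x)|\le C(x|\Delta^kx)$. Under this estimate, the commutator theorem of Faris and Lavine \cite{FL} says that $X$ is essentially skew-adjoint, and that $e^{tX}$ preserves $W^k$ with norm at most $e^{C|t|}$. Differentiating $e^{-tX}(e^{tX}x\cdot e^{tX}y)$ shows that $e^{tX}$ is a $*$-automorphism of $\Pp^\infty$. It preserves $\tau$, so it extends to $P$ and $P''$. By Duhamel's formula, $e^{v\cdot X}x$ is smooth in $v$ for $x\in\Pp^\infty$.

Write $[X,X_i]=\sum_jc_{ij}X_j+\ad b_i$ with central $c_{ij}$. The derivations $X_i(t):=e^{tX}X_ie^{-tX}$ solve the linear system
\[
X_i'(t)=\sum_je^{tX}(c_{ij})\,X_j(t)+\ad e^{tX}(b_i).
\]
The topology of $\Pp^\infty$ is defined by the sums of the operator norms $\|X_{j_1}\cdots X_{j_l}x\|$ with $l\le k$, and these are submultiplicative up to constants. So the Dyson series converges. It expresses $X_i(t)$ as an element of $\Mm$ whose coefficients are smooth in $(t,v)$. This proves (i). Duhamel's formula then gives (ii).

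For (iii), put $\Delta_v:=1-\sum_iY_i(v)^2$. This is a norm-smooth family of operators $W^{k+2}\to W^k$ with $\Delta_0=\Delta$. It is therefore invertible for $|k|\le s+2$ and for $v$ in a neighbourhood $U$ of $0$. By (ii),
\[
\alpha_v=\Delta_v^{-1}\alpha_v-\sum_i\Delta_v^{-1}Y_i(v)\frac{\partial\alpha_v}{\partial v_i}.
\]
Let $B(v)$ be a smooth family of operators with compact support in $U$. Integration by parts gives
\[
\int B\,\alpha_v\,dv=\int\Big(B\Delta_v^{-1}+\sum_i\frac{\partial}{\partial v_i}\big(B\Delta_v^{-1}Y_i\big)\Big)\alpha_v\,dv .
\]
On the range of Sobolev spaces under consideration, the new family has order one less than $B$. We start from $B=\psi$ and apply this $2s$ times.
\end{proof}

\end{document}
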